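\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Reg}{\operatorname{Reg}}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}

\begin{document}

\title{The branching set in a spectral optimal partition problem with volume and inclusion constraints}
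\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider disjoint open subsets of a box $\Omega\subset\R^N$ that minimize the sum of their first Dirichlet eigenvalues under a constraint on the total volume. Mazzoleni, Santos and Tavares proved that their boundaries are $C^{1,\alpha}$ near contact points. We prove, in every dimension, that the set of branching points is $(N-2)$-rectifiable and has finite $\cH^{N-2}$ measure, and that the regular part of the free boundary is analytic outside it. If $\partial\Omega$ is analytic, the same holds for the branching points on $\partial\Omega$. The result also applies to the two-phase Bernoulli problem.

The main step is a strong unique continuation theorem at contact points. It is combined with a blowup analysis and with the covering method of Naber and Valtorta.
\end{abstract}

\maketitle

\section{Introduction}

Given $k\in\mathbb N$, a bounded Lipschitz domain $\Omega\subset\R^N$ with $N\ge2$, and $a\in(0,|\Omega|)$, we consider the problem
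\begin{equation}\label{eq:pb}
\inf\Big\{\sum_{i=1}^k\lambda_1(\omega_i):\ \omega_i\subset\Omega\text{ nonempty, open and pairwise disjoint},\ \sum_{i=1}^k|\omega_i|=a\Big\}.
\end{equation}
Let $(\Omega_1,\dots,\Omega_k)$ be a solution. Mazzoleni, Santos and Tavares \cite[Theorem 1.1]{MST} proved that $\partial\Omega_i$ is the disjoint union of three sets:
\begin{itemize}
\item $\Gamma_{OP}(\partial\Omega_i)$, the points of $\partial\Omega_i\cap\Omega$ that lie on no other $\partial\Omega_j$;
\item $\Gamma_{TP}(\partial\Omega_i)$, the points of $\partial\Omega_i\cap\Omega$ that lie on exactly one other $\partial\Omega_j$;
\item $\Gamma_B(\partial\Omega_i)=\partial\Omega_i\cap\partial\Omega$.
\end{itemize}
They also proved that $\partial\Omega_i\cap\Omega$ has a regular part $\Reg(\partial\Omega_i\cap\Omega)$, of class $C^{1,\alpha}$, which contains $\Gamma_{TP}(\partial\Omega_i)$ and omits only a set of dimension at most $N-5$. If $\Omega$ is $C^{1,1}$, the regular part $\Reg(\partial\Omega_i)$ also contains $\Gamma_B(\partial\Omega_i)$.

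Two boundaries that meet are tangent, and this theorem gives no bound on the set where they separate. We study this set. The \emph{interior} and the \emph{boundary branching sets} are
\[
\cB=\bigcup_{i=1}^k\Gamma_{TP}(\partial\Omega_i)\cap\overline{\Gamma_{OP}(\partial\Omega_i)},\qquad
\cB_\partial=\bigcup_{i=1}^k\Gamma_{B}(\partial\Omega_i)\cap\overline{\Gamma_{OP}(\partial\Omega_i)}.
\]

\begin{theorem}\label{thm:main}
Let $\Omega\subset\R^N$ be a bounded Lipschitz domain. Every solution of \eqref{eq:pb} has the following properties.
\begin{enumerate}
\item The set $\cB$ is compact and $(N-2)$-rectifiable, and there is $C>0$ such that
\[
|\{x\in\R^N:\dist(x,\cB)<r\}|\le Cr^2\qquad\text{for all }r\in(0,1).
\]
In particular $\cH^{N-2}(\cB)<\infty$, and $\cB$ is finite if $N=2$.
\item For each $i$, $\Reg(\partial\Omega_i\cap\Omega)\setminus\cB$ is a real analytic hypersurface.
\item If $\partial\Omega$ is real analytic, then (1) also holds for $\cB_\partial$, and $\Reg(\partial\Omega_i)\setminus(\cB\cup\cB_\partial)$ is real analytic. In particular, if $N=2$, each $\partial\Omega_i$ is analytic outside a finite set.
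\end{enumerate}
\end{theorem}

\begin{remark}
The dimension $N-2$ is attained whenever a connected component of $\Reg(\partial\Omega_i\cap\Omega)$ contains both a one-phase point and a relatively open set of two-phase points. Indeed, $\cB$ then disconnects this component, so $\cH^{N-2}(\cB)>0$. We do not claim that $\cB$ is a manifold.
\end{remark}

Theorem \ref{thm:main} follows from a local statement which does not use minimality.

\begin{theorem}\label{thm:local}
Let $\alpha\in(0,1/4)$, $\kappa\in[0,1]$ and $\lambda_1,\lambda_2\in\R$. Let $D_1,D_2\subset\R^N$ be disjoint open sets, of class $C^{1,2\alpha}$ near $0\in\partial D_1\cap\partial D_2$. Suppose that, near $0$, the functions $u_i\in C^{1,2\alpha}(\overline D_i)$ satisfy
\[
\begin{cases}
-\Delta u_i=\lambda_iu_i,\quad u_i>0&\text{in }D_i,\\
u_i=0&\text{on }\partial D_i,\\
|\nabla u_i|=1&\text{on }\partial D_i\setminus\partial D_{3-i},\\
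|\nabla u_1|\ge1,\quad|\nabla u_2|^2-1=\kappa(|\nabla u_1|^2-1)&\text{on }\partial D_1\cap\partial D_2.
\end{cases}
\]
Let $\mathcal D=\{x\in\partial D_1\cap\partial D_2:|\nabla u_1(x)|=1\}$, and assume $0\in\mathcal D$. Then there is a ball $B$ centered at $0$ such that one of the following holds:
\begin{enumerate}
\item $\partial D_1\cap B=\partial D_2\cap B=\mathcal D\cap B$;
\item $\mathcal D\cap B$ is $(N-2)$-rectifiable and, for every $r\in(0,1)$, it is covered by $Cr^{2-N}$ balls of radius $r$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:bern}
Let $\Lambda_\pm>0$, and let $u$ be a local minimizer of $\int|\nabla u|^2+\Lambda_+|\{u>0\}|+\Lambda_-|\{u<0\}|$ in an open subset of $\R^N$. Then the relative boundary of $\partial\{u>0\}\cap\partial\{u<0\}$ in $\partial\{u>0\}$ is $(N-2)$-rectifiable and has locally finite $\cH^{N-2}$ measure.
\end{corollary}

\subsection{State of the art and related problems}

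The regularity theorem of \cite{MST} relies on \cite{RTV} at one-phase points and on \cite{DSV1} at two-phase points. The critical dimension for one-phase singularities has since been shown to be $7$ \cite{OAI}, which lowers the bound $N-5$ to $N-7$. We do not use this fact.

\smallbreak
\noindent\textbf{Branching in Bernoulli problems.} The closest results concern harmonic functions. Special planar cases, and examples with isolated branching points, are treated in \cite{DSV2}. Ferreri, Spolaor and Velichkov \cite{FSV2} proved that the branching set of the planar two-phase problem is locally finite, by means of a Weierstrass representation. They also showed that this fails for smooth nonanalytic weights. In \cite{FSV1} they proved, in any dimension, that the branching set of the one-phase problem on an analytic fixed boundary has Hausdorff dimension at most $N-2$. They deduced the same bound for two phases under the assumption that an analytic hypersurface separates them.

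Theorem \ref{thm:local} removes this assumption, allows the terms $\lambda_iu_i$, and strengthens the dimension bound to finite measure and rectifiability. To our knowledge, no unconditional bound on the two-phase branching set was known for $N\ge3$, nor for eigenfunctions in the plane.

\smallbreak
\noindent\textbf{Related tools.} Our unique continuation theorem is a nonlinear, two-sided relative of the local Hopf lemma of Baouendi and Rothschild \cite{BR}, which Berhanu \cite{Ber} extended to linear analytic operators. For the thin obstacle problem, finite measure and rectifiability are due to Focardi and Spadaro \cite{FoS}. Section \ref{sec:measure} follows the scheme of that paper and of \cite{NV,DMSV}.

\subsection{Strategy of the proof}

In Section \ref{sec:half}, a hodograph transform gives two functions on a half-ball, with Neumann data proportional to a function $g\ge0$. The sum $d$ of their traces is the gap between the two boundaries. The sum of the two functions satisfies no useful equation, and a priori there is no analytic solution to compare them with. This is the main difficulty.

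In Section \ref{sec:uc} we show that $d$ and $g$ cannot both vanish to infinite order at a point unless they vanish nearby. The idea is to look at the Taylor coefficients of the spherical means of $d$. A nonnegative Neumann datum contributes to all the even coefficients with a positive sign, uniformly in the order. If $g$ has size $\eps$, this sign survives the nonlinearity up to order $L\log(1/\eps)$, where $L$ can be taken arbitrarily large at small scales. The outcome is a three-ball inequality. The analytic estimates use complex scaling \cite{AC}, in the form of the parameter trick \cite{Ang}, and the contour method of \cite{FO}.

In Section \ref{sec:blow} we show that, at points of finite order, $d$ and $g$ are approximated by the Cauchy data of solutions of the thin obstacle problem. Section \ref{sec:measure} contains the measure estimate, and Section \ref{sec:end} concludes the proofs. The appendix states the results that we quote.

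\smallbreak
\noindent\textbf{Notation.} We set $n=N-1$, write $x=(x',y)\in\R^n\times\R$, and identify $\R^n$ with $\{y=0\}$. We put $B_r^+=B_r\cap\{y>0\}$ and $B_r'=B_r\cap\R^n$. The $C^\alpha$ norm is $\|\cdot\|_\alpha$. Constants depend only on $N$ and $\alpha$ unless otherwise indicated. If $u$ is analytic at $0$, then $u^{(j)}$ is the homogeneous term of degree $j$ in its Taylor series, and $[u]_j=\sup_{B_1^+}|\nabla u^{(j)}|$. For functions on $\R^n$, the supremum is taken over $B_1'$.

\section{A problem in the half-space. Auxiliary solutions and analytic estimates}\label{sec:half}

\subsection{The hodograph transform}

In the setting of Theorem \ref{thm:local}, rotate so that $\nabla u_1(0)=e_N$. Let $\tilde u_1=u_1$ and $\tilde u_2(x',y)=u_2(x',-y)$. As in \cite{KN}, define $w_i$ near $0$, for $y\ge0$, by $\tilde u_i(x',y+w_i(x',y))=y$. Then $\nabla w_i(0)=0$, and $\partial D_1,\partial D_2$ are the graphs of $w_1(\cdot,0)$ and $-w_2(\cdot,0)$. Set
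\[
\ba(p)=\Big(\frac{p'}{1+p_N},\ \frac12-\frac{1+p'\cdot p'}{2(1+p_N)^2}\Big)=p+\bb(p).
\]
The map $\bb$ is holomorphic near $0\in\C^N$, and $\bb(p)=O(|p|^2)$. The chain rule gives
\[
\ba(\nabla w_i)=\big(-\nabla'\tilde u_i,\tfrac12(1-|\nabla\tilde u_i|^2)\big),\qquad\operatorname{div}\ba(\nabla w_i)=-\Delta\tilde u_i=\lambda_iy.
\]
We say that $w$ \emph{solves $P(\lambda,h)$ in $B_r^+$} if
\[
\int_{B_r^+}\big(\ba(\nabla w)-\tfrac\lambda2y^2e_N\big)\cdot\nabla\varphi=\int_{B_r'}h\varphi\qquad\text{for all }\varphi\in C_c^\infty(B_r).
\]

\begin{definition}
Let $\kappa_1=1$ and $\kappa_2=\kappa$. An \emph{$\eta$-pair} consists of real solutions $w_i$ of $P(\lambda_i,\kappa_ig)$ in $B_2^+$, $i=1,2$, such that
\[
g\ge0,\qquad\|\nabla w_i\|_{C^{2\alpha}(B_2^+)}+|\lambda_i|\le\eta .
\]
We set $d=(w_1+w_2)|_{B_2'}$. The pair is \emph{complementary} if $d\ge0$ and $dg=0$.
\end{definition}

Note that $\|g\|_{C^{2\alpha}}\le C\eta$. If $x\in\R^n$ and $B_{2r}(x)\subset B_2$, the functions $w_i(x+r\,\cdot)/r$ form again an $\eta$-pair, with data $\lambda_ir^2$ and $g(x+r\,\cdot)$. After such a rescaling, the functions $w_i$ constructed above form a complementary $\eta$-pair, with $\eta$ as small as we wish. The set $\mathcal D$ is the graph of $w_1$ over $\{d=g=0\}$.

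Adding variables on which nothing depends replaces $\mathcal D$ by $\mathcal D\times\R^j$. Both alternatives of Theorem \ref{thm:local} pass from this product to $\mathcal D$; for rectifiability, use slicing \cite[3.2.22]{Fed}. Hence \emph{in Sections \ref{sec:half}--\ref{sec:measure} we assume that $n$ is odd and $n\ge3$}. We also assume throughout that $\eta$ is small.

\subsection{Auxiliary solutions}

Let $\cN_0(x,\xi)$ be the Neumann function of the half-space, so that $\cN_0(x,z)=c_N|x-z|^{2-N}$ for $z\in\R^n$. Set
\[
\cS h=\int_{\R^n}\cN_0(\cdot,z)h(z)\,dz,\qquad\cT F=\int_{\R^N_+}\nabla_\xi\cN_0(\cdot,\xi)\cdot F(\xi)\,d\xi.
\]
Then $\int\nabla\cS h\cdot\nabla\varphi=\int h\varphi$ and $\int\nabla\cT F\cdot\nabla\varphi=\int F\cdot\nabla\varphi$. By the Schauder estimates, both operators map $C^\alpha$ data supported in $B_2$ boundedly into $C^{1,\alpha}(\overline{B_2^+})$.

Fix $\chi_0\in C_c^\infty(B_2)$ with $\chi_0=1$ on $B_1$. Let $h\in C^\alpha(\R^n;\C)$ be supported in $\overline{B_1'}$ and have small norm. By the contraction principle, the equation
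\[
W=w_i-\kappa_i\cS h-\cT\big(\chi_0[\bb(\nabla W)-\bb(\nabla w_i)]\big)
\]
has a unique solution $W=W_i(h)$ close to $w_i$ in $C^{1,\alpha}(\overline{B_2^+})$. It depends holomorphically on $h$, and
\begin{equation}\label{eq:W}
W_i(h)\text{ solves }P(\lambda_i,\kappa_i(g-h))\text{ in }B_1^+,\qquad\|W_i(h)-w_i\|_{C^{1,\alpha}}\le C\|h\|_\alpha.
\end{equation}
We set $\Phi(h)=(W_1(h)+W_2(h))|_{B_1'}$, so that $\Phi(0)=d$. The derivative of $W_i$ at $h$ in the direction $f$ is $-\kappa_iV_i$, where
\begin{equation}\label{eq:V}
V_i=\cS f-\cT\big((A_i(h)-\Id)\nabla V_i\big),\qquad A_i(h)=\Id+\chi_0D\bb(\nabla W_i(h)).
\end{equation}
We write $R(h)f=(V_1+\kappa V_2)|_{B_1'}=-D\Phi(h)f$.

For $z\in B_1'$, let $Y$ and $Y'$ be the spaces of functions and of vector fields on $\overline{\R^N_+}\setminus\{z\}$ with finite norms
\[
\|U\|_Y=\sup_{r>0}r^{N-2}\|U(z+r\,\cdot)\|_{C^{1,\alpha}(B_2^+\setminus B_1)},\qquad
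\|F\|_{Y'}=\sup_{r>0}r^{N-1}\|F(z+r\,\cdot)\|_{C^{\alpha}(B_2^+\setminus B_1)}.
\]
The operator $\cT:Y'\to Y$ is bounded. This follows from the identity $\int|x-\xi|^{1-N}|\xi|^{1-N}d\xi=C|x|^{2-N}$ and the Schauder estimates on annuli. Hence the equation $\cN=\cN_0(\cdot,z)-\cT((A_i(h)-\Id)\nabla\cN)$ has a unique solution $\cN_i(\cdot,z)\in Y$, and
\begin{equation}\label{eq:green}
\|\cN_i(\cdot,z)\|_Y\le C,\qquad V_i=\int\cN_i(\cdot,z)f(z)\,dz .
\end{equation}
For the last identity, fix $1<p<N/(N-1)$. By the Calder\'on--Zygmund estimate, the Neumann series defining $V_i$ and $\cN_i$ converge in $W^{1,p}(B_2^+)$, and the identity holds term by term.

\subsection{The radius of convergence of the Taylor series}

It is essential that $\delta$ can be taken arbitrarily small in the next lemma.

\begin{lemma}\label{lem:taylor}
For every $\delta\in(0,1/2]$ there are $\eta_\delta,C_\delta>0$ with the following property. Let $u,\tilde u\in C^{1,\alpha}(\overline{B_1^+};\C)$ solve $P(\lambda,0)$ in $B_1^+$, with $\eps:=\|\nabla u\|_\alpha+\|\nabla\tilde u\|_\alpha+|\lambda|\le\eta_\delta$. Then $u=\sum_ju^{(j)}$ in $B^+_{e^{-\delta}}$, and for $j\ge1$
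\[
[u]_j\le C_\delta e^{\delta j}\eps,\qquad[u-\tilde u]_j\le C_\delta e^{\delta j}\|\nabla u-\nabla\tilde u\|_\alpha .
\]
\end{lemma}

\begin{proof}
\textbf{Step 1.} (Deforming the equation) Take a smooth function $\chi=\chi(|x|)$, compactly supported in $B_1$, equal to $1$ on $B_{e^{-\delta}}$, with $|x||\chi'|\le2/\delta$. For $\zeta$ in the rectangle $\mathcal Z=\{|\mathrm{Re}\,\zeta|<\delta/4,\ |\mathrm{Im}\,\zeta|<4\}$, put $\Xi(x)=e^{\zeta\chi}x$ and $\gamma=1+\zeta|x|\chi'$. Then $\mathrm{Re}\,\gamma\ge1/2$. With $\hat x=x/|x|$, let
\begin{align*}
A_\zeta&=\det(D\Xi)\,D\Xi^{-1}D\Xi^{-T}=e^{(N-2)\zeta\chi}\big(\gamma^{-1}\hat x\otimes\hat x+\gamma(\Id-\hat x\otimes\hat x)\big),\\
\bb_\zeta(x,p)&=\det(D\Xi)\,D\Xi^{-1}\big(\bb(D\Xi^{-T}p)-\tfrac\lambda2\Xi_N^2e_N\big).
\end{align*}
Fix $\tilde\chi\in C_c^\infty(B_1)$ equal to $1$ on the support of $\chi$. For real $\zeta$, the map $\Xi$ is a diffeomorphism of $B_1^+$. By a change of variables, $v=u\circ\Xi-u$ satisfies
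\begin{equation}\label{eq:def}
\int A_\zeta\nabla v\cdot\nabla\varphi=\int\tilde\chi\,\big[(\Id-A_\zeta)\nabla u+\bb_0(x,\nabla u)-\bb_\zeta(x,\nabla u+\nabla v)\big]\cdot\nabla\varphi .
\end{equation}
The cutoff $\tilde\chi$ is harmless, since the bracket vanishes outside the support of $\chi$.

\smallbreak
\noindent\textbf{Step 2.} (Solving for complex $\zeta$) We work with functions in $H^1(B_1^+)$ that vanish on $\partial B_1$. Let $\nu=(N-2)/2$, $V=(|x|e^{\zeta\chi})^\nu v$ and $\varphi=(|x|e^{\zeta\chi})^{-\nu}\overline V$. In the coordinates $s=\log|x|$, $\omega=\hat x$, the left side of \eqref{eq:def} equals
\[
\iint\big(\gamma^{-1}|\partial_sV|^2+\gamma\nu^2|V|^2+\gamma|\nabla_\omega V|^2\big)\,ds\,d\omega .
\]
Its real part is at least $c_\delta\|\nabla v\|_2^2$, and $\varphi$ is $\overline v$ times a smooth nonvanishing function. Thus the linear problem is uniquely solvable, by the Lax--Milgram lemma. Up to a scalar factor, $A_\zeta$ has positive definite real part, so Schauder estimates hold in every $\overline{B^+_{r}}$ with $r<1$.

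For small $\eps$, the contraction principle now gives a solution $v_\zeta$ of \eqref{eq:def} whose $C^{1,\alpha}$ norm on the support of $\tilde\chi$ is at most $C_\delta\eps$. It is holomorphic in $\zeta\in\mathcal Z$ and Lipschitz with respect to $\nabla u\in C^\alpha$. By uniqueness, $v_\zeta=u\circ\Xi-u$ for real $\zeta$.

\smallbreak
\noindent\textbf{Step 3.} (Conclusion) For $|x|\le e^{-\delta}$, the function $e^{-\zeta}\nabla(u+v_\zeta)(x)$ is a holomorphic extension of $\nabla u(e^\zeta x)$ to $\mathcal Z$. Apply this to the points $e^\sigma x$, $\sigma\le0$. We obtain an extension to the half-strip $\{\mathrm{Re}\,\zeta<\delta/4,\ |\mathrm{Im}\,\zeta|<4\}$, bounded by $C_\delta\eps$.

Since $u$ is analytic at $0$ (Theorem \ref{thm:morrey}), the extension is $2\pi i$-periodic for very negative $\mathrm{Re}\,\zeta$, and hence everywhere. So $t\mapsto\nabla u(tx)$ extends holomorphically to the unit disc, where it is bounded by $C_\delta\eps$. Cauchy's estimates give the first inequality. The second follows in the same way from the Lipschitz dependence of $v_\zeta$ on $\nabla u$.
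\end{proof}

Taking $\delta=1/2$ and rescaling, we find that, if $h=g$ on $B'_{s/2}$ and $s\le1$, then
\begin{equation}\label{eq:crude}
[W_i(h)]_j\le C(\eta+\|h\|_\alpha)(4/s)^{j-1}.
\end{equation}
Recall that a polynomial of degree $j$ bounded by $1$ on $B_1^+$ is bounded by $C^j$ on the unit ball of $\C^N$. Hence, if $h=g$ on $B'_{1/2}$, then $A_i(h)$ extends holomorphically to a complex ball of universal radius, where $|A_i(h)-\Id|\le C(\eta+\|h\|_\alpha)$.

\section{Unique continuation at contact points}\label{sec:uc}

For an $\eta$-pair, set $E(r)=\sup_{B_r'}(g+|\nabla d|)$. We call the pair \emph{flat} if $E(r)=O(r^j)$ as $r\to0$, for every $j$. This section is devoted to the following result, which does not require complementarity.

\begin{theorem}\label{thm:uc}
There is $\eta>0$ such that every flat $\eta$-pair satisfies $g=|\nabla d|=0$ in $B_1'$.
\end{theorem}

\subsection{A sign property of the Neumann function}

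Let $\cL_\ell(u)$ be the average of $u^{(\ell)}$ over $S^{n-1}\subset\R^n$. It is the coefficient of $t^\ell$ in the mean of $u$ over $tS^{n-1}$, and $|\cL_\ell(u)|\le[u]_\ell$.

\begin{lemma}\label{lem:sign}
There are $s_0\in(0,1/2)$ and $c_0>0$ with the following property. Let $h$ be real, with $h=g$ on $B'_{1/2}$, and let $\eta+\|h\|_\alpha$ be small enough. Then the functions $\cN_i$ in \eqref{eq:green} satisfy
\[
\cL_\ell(\cN_i(\cdot,z))\ge\frac{c_0}{\ell}\,|z|^{1-n-\ell}\qquad\text{for }0<|z|\le s_0\text{ and all even }\ell\ge2 .
\]
\end{lemma}

\begin{proof}
After a rotation and a dilation, we may assume $z=e_1$. The dilation preserves the norms of $Y$ and $Y'$. The matrix $A=A_i(h)$ is now holomorphic and close to $\Id$ on a complex ball, whose radius is as large as we wish if $s_0$ is small. Write $\cN=\cN_i(\cdot,e_1)$. For small $\rho>0$ and real $\phi$, let $\Psi(\rho,\cos\phi)$ be the average of
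\[
\rho^{N-2}\cN\big(e_1-\rho(\cos\phi\,e_1+\sin\phi\,\omega')\big)
\]
over the unit vectors $\omega'\in\R^n$ orthogonal to $e_1$. The same formula is used for $\rho<4$.

\smallbreak
\noindent\textbf{Step 1.} (Complex rotations and dilations) We claim that, given $K,\eps>0$, if $s_0$ and $\eta+\|h\|_\alpha$ are small, then $\Psi$ extends holomorphically to
\[
\{(\rho,c)\in\C^2:\ \rho\notin(-\infty,0],\ |\rho|<4,\ |c|<K\},
\]
and $|\Psi-c_N|\le\eps$ there.

In this step we move the pole to the origin. Fix $\omega'$, and let $J$ be the generator of the rotations of the plane spanned by $e_1$ and $\omega'$. Let $Z=\zeta\Id+\phi J$, where $\zeta,\phi\in\C$ and $|\zeta|,|\phi|<K'$, with $K'=K'(K)$ large. Take a smooth radial $\chi:\R^N\to[0,1]$ with compact support, equal to $1$ on $B_4$, and with $|x||\nabla\chi|+|x|^2|D^2\chi|\le\eps_1$. Put $\Xi(x)=e^{\chi Z}x$ and $P=\Id+Zx\otimes\nabla\chi$. Then
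\[
\det(D\Xi)\,D\Xi^{-1}A(\Xi)D\Xi^{-T}=e^{(N-2)\zeta\chi}A_Z,\qquad A_Z=\det(P)\,P^{-1}e^{-\chi\phi J}A(\Xi)e^{\chi\phi J}P^{-T}.
\]
Choose first $\eps_1$, and then $s_0$ and $\eta+\|h\|_\alpha$, small. Then $A_Z$ is defined and holomorphic in $Z$, and multiplication by $A_Z-\Id$ has small norm on $Y'$. Therefore
\begin{equation}\label{eq:UZ}
U=\cN_0(\cdot,0)-\cT\big((A_Z-\Id)\nabla U-(N-2)\zeta\,UA_Z\nabla\chi\big)
\end{equation}
has a unique solution $U_Z\in Y$. It is holomorphic in $Z$, and $\|U_Z-\cN_0(\cdot,0)\|_Y\le\eps$.

For real $Z$, the map $\Xi$ is a diffeomorphism of the half-space. A change of variables shows that $e^{(N-2)\zeta\chi}\cN\circ\Xi\in Y$ satisfies the weak form of \eqref{eq:UZ}. It thus equals $U_Z$, because a harmonic function with zero Neumann data that decays at infinity vanishes. So, for $0<r\le4$ and real $Z$,
\[
r^{N-2}U_Z(-re_1)=(re^\zeta)^{N-2}\cN\big(-re^\zeta(\cos\phi\,e_1+\sin\phi\,\omega')\big).
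\]
By the identity theorem, the left side is a holomorphic function of $(\log r+\zeta,\phi)$. Its average in $\omega'$ is even and $2\pi$-periodic in $\phi$, so it is a holomorphic function of $\cos\phi$. The claim follows.

\smallbreak
\noindent\textbf{Step 2.} (Continuation of the spherical mean) For $0<t<1$, let $\cM(t)$ be the mean of $\cN$ over $tS^{n-1}$. For $\omega\in S^{n-1}$, write $\rho=|t\omega-e_1|=1+ts$, with $s\in[-1,1]$. Then
\[
d\omega_1=-\rho\,ds,\qquad 1-\omega_1^2=\tfrac14(1-s^2)\big((1+\rho)^2-t^2\big),\qquad\cos\phi=\frac{\rho^2+1-t^2}{2\rho}.
\]
Hence, for a dimensional constant $C_n$,
\begin{equation}\label{eq:mean}
\cM(t)=C_n\int_{-1}^1\Psi\Big(\rho,\frac{\rho^2+1-t^2}{2\rho}\Big)\,\rho^{2-n}\Big[(1-s^2)\big((1+\rho)^2-t^2\big)\Big]^{\frac{n-3}2}ds .
\end{equation}
The exponent $(n-3)/2$ is a nonnegative integer. Let $\mathcal G$ be the disc $\{|t|<3/2\}$ with the two closed sectors $\{|\arg(\pm t-1)|\le\pi/4\}$ removed. For $t\in\mathcal G$ and $s\in[-1,1]$, the number $\rho=1+ts$ satisfies
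\[
|\arg\rho|\le3\pi/4,\qquad c\,(|1-t^2|+1-s^2)\le|\rho|\le5/2 .
\]
Indeed, for $s=-\tau\le0$ we have $\rho=(1-\tau)+\tau(1-t)$ and $|\arg(1-t)|\le3\pi/4$, and the case $s\ge0$ is symmetric.

It follows that the second argument of $\Psi$ is bounded by a universal $K$, and that the square bracket is $O(|\rho|^2)$. For fixed $s$, these bounds persist when $t$ varies in a disc of radius $|\rho|/4$. By Step 1, \eqref{eq:mean} extends $\cM$ holomorphically to $\mathcal G$.

Let $\cM_0$ be given by \eqref{eq:mean} with $c_N$ in place of $\Psi$. The integrand of $\cM-\cM_0$ is $O(\eps/|\rho|)$. By Cauchy's estimate, its derivative in $t$ is $O(\eps/|\rho|^2)$. Integrating in $s$, we get
\begin{equation}\label{eq:Mprime}
|(\cM-\cM_0)'(t)|\le\frac{C\eps}{|1-t^2|}\qquad\text{in }\mathcal G.
\end{equation}

\smallbreak
\noindent\textbf{Step 3.} (The coefficients) Remove from the disc $\{|t|<5/4\}$ the discs $\{|t\mp1|\le1/(10\ell)\}$ and the sectors $\{|\arg(\pm t-1)|\le\pi/3\}$. Apply Cauchy's formula on the boundary of the remaining region. On the four segments we have $|t|\ge1+\sigma/2$, where $\sigma=|t\mp1|$, and
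\[
\int_{1/(10\ell)}^\infty(1+\sigma/2)^{-\ell}\,\frac{d\sigma}\sigma\le C .
\]
By \eqref{eq:Mprime}, the arcs also contribute at most $C\eps$. So the coefficient of $t^\ell$ in $\cM-\cM_0$ is at most $C\eps/\ell$ in modulus.

Finally, $\cM_0$ is the spherical mean of $c_N|x'-e_1|^{1-n}$. Let $(\cdot)_j$ be the rising factorial. In $\R^n$ we have $\Delta^j|x'|^{1-n}=4^j(\frac{n-1}2)_j(\frac12)_j|x'|^{1-n-2j}$. By Pizzetti's formula, the coefficient of $t^{2j}$ in $\cM_0$ is
\[
c_N\frac{(\frac{n-1}2)_j(\frac12)_j}{(\frac n2)_j\,j!}\ge\frac cj\qquad(j\ge1).
\]
It remains to choose $\eps$ small.
\end{proof}

\subsection{A three-ball inequality}

\begin{proposition}\label{prop:three}
There are $\rho_0\in(0,1/8)$ and $\vartheta_0\in(0,1)$ with the following property. For every $L\ge1$ there is $\eta>0$ such that every $\eta$-pair satisfies
\[
E(4\rho_0)\le\max\{E(\rho_0)^{\vartheta_0},E(1)^L\},
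\]
and every flat $\eta$-pair satisfies $E(4\rho_0)\le E(1)^L$.
\end{proposition}

\begin{proof}
Let $r=s_0/16$ and $\rho_0=r/64$. We fix $\delta\in(0,1/2]$, to be chosen at the end, and take $\eta$ small depending on $\delta$. Note that $E(1)\le C\eta$; we may assume $E(1)>0$. Let $\rho=\rho_0$ or, if the pair is flat, let $\rho\in(0,\rho_0]$ be arbitrary.

Take a smooth nonincreasing function $\theta$, equal to $1$ on $[0,e^{-\delta}]$ and to $0$ on $[1,\infty)$. For $0<s\le1$, set
\[
h_s=\theta(|x'|/s)\,g,\qquad f_s=\partial_sh_s\ge0 .
\]
The function $f_s$ is supported in $\{e^{-\delta}s\le|x'|\le s\}$, and $\partial_s\Phi(h_s)=-R(h_s)f_s$. Interpolating with the $C^{2\alpha}$ bound on $g$, and using $g(0)=0$ in the flat case, we get
\begin{equation}\label{eq:hs}
\eps:=\sup_{\rho\le s\le1}\|h_s\|_\alpha\le C_\delta E(1)^{1/2},\qquad\|h_\rho\|_\alpha\le C_\delta\rho^{-\alpha}E(\rho)^{1/2}.
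\end{equation}

\smallbreak
\noindent\textbf{Step 1.} (The sign survives the nonlinearity) Let $h$ be complex, with $\|h\|_\alpha\le c_\delta$ and $h=g$ on $B'_{e^{-\delta}s}$. Let $V_i$ solve \eqref{eq:V} with $f=f_s$. By \eqref{eq:green},
\[
\|(\nabla V_i)(e^{-2\delta}s\,\cdot)\|_{C^\alpha(B_1^+)}\le C_\delta s^{-n}\|f_s\|_{L^1}.
\]
Apply the second estimate of Lemma \ref{lem:taylor}, at scale $e^{-2\delta}s$, to $W_i(h+\tau f_s)$ and $W_i(h)$, and let $\tau\to0$. This gives
\begin{equation}\label{eq:Rj}
[R(h)f_s]_j\le C_\delta e^{3\delta j}s^{1-n-j}\|f_s\|_{L^1}.
\end{equation}
The function $R(h)f_s$ is holomorphic in $h$. By the uniform bounds \eqref{eq:Rj}, so are its Taylor coefficients. Cauchy's estimate along the complex line $h=h_1+\tau(h_s-h_1)$, $|\tau|\le c_\delta/(4\eps)$, yields
\[
|\cL_\ell(R(h_s)f_s)-\cL_\ell(R(h_1)f_s)|\le C_\delta\,\eps\,e^{3\delta\ell}s^{1-n-\ell}\|f_s\|_{L^1}.
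\]
On the other hand, let $s\le s_0$ and let $\ell\ge2$ be even. By \eqref{eq:green} and Lemma \ref{lem:sign}, $\cL_\ell(R(h_1)f_s)\ge c_0\ell^{-1}s^{1-n-\ell}\|f_s\|_{L^1}$. From now on, let $\ell$ be even, with
\begin{equation}\label{eq:ell}
2\le\ell\le\frac1{8\delta}\log\frac1{E(1)}.
\end{equation}
By \eqref{eq:hs}, $\eps\ell e^{3\delta\ell}\le C_\delta E(1)^{1/8}\log(1/E(1))$, which is small with $\eta$. Therefore $\cL_\ell(R(h_s)f_s)\ge\frac{c_0}{2\ell}s^{1-n-\ell}\|f_s\|_{L^1}$ for $\rho\le s\le s_0$. Integrating in $s$, we obtain
\begin{equation}\label{eq:I}
\mathcal I:=\int_\rho^{s_0}s^{1-n-\ell}\|f_s\|_{L^1}\,ds\le C\ell\,\big([\Phi(h_\rho)]_\ell+[\Phi(h_{s_0})]_\ell\big).
\end{equation}

\smallbreak
\noindent\textbf{Step 2.} (The estimate of $g$) By \eqref{eq:crude},
\begin{equation}\label{eq:Phij}
[\Phi(h_s)]_j\le(4/s)^{j-1}\qquad\text{for }\rho\le s\le1 .
\end{equation}
Thus, for $\omega\in S^{n-1}$, the function $t\mapsto\nabla\Phi(h_\rho)(t\omega)$ is holomorphic and bounded by $2$ in $\{|t|\le\rho/8\}$. By \eqref{eq:W} and \eqref{eq:hs}, it is bounded by $C_\delta\rho^{-\alpha}E(\rho)^{1/2}$ on the real diameter. The two-constants theorem on $\{|t|\le\rho/16\}$ and Cauchy's estimates give
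\begin{equation}\label{eq:inner}
[\Phi(h_\rho)]_j\le C_\delta(16/\rho)^jE(\rho)^\vartheta,
\end{equation}
where $\vartheta\in(0,1/2]$ is an absolute constant. Set
\[
\mathcal E=2^{-\ell}+\rho^{-\ell}E(\rho)^\vartheta .
\]
Then \eqref{eq:I}--\eqref{eq:inner} yield $r^\ell\mathcal I\le C_\delta\mathcal E$, and so $\|h_r\|_{L^1}\le\|h_\rho\|_{L^1}+r^\ell\mathcal I\le C_\delta\mathcal E$. By interpolation with the $C^{2\alpha}$ bound,
\begin{equation}\label{eq:hr}
\|h_r\|_\alpha\le C_\delta\mathcal E^{\vartheta_1},\qquad\vartheta_1=\frac\alpha{n+2\alpha}.
\end{equation}

\smallbreak
\noindent\textbf{Step 3.} (The estimate of $d$) We have $\Phi(h_r)=\Phi(h_\rho)-\int_\rho^rR(h_s)f_s\,ds$. For $1\le j\le\ell$, \eqref{eq:Rj} and \eqref{eq:inner} give
\[
(r/16)^{j-1}[\Phi(h_r)]_j\le C_\delta\big((r/\rho)^jE(\rho)^\vartheta+(e^{3\delta}/16)^jr^\ell\mathcal I\big)\le C_\delta2^{-j}\mathcal E .
\]
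For $j>\ell$, the left side is at most $4^{1-j}$, by \eqref{eq:Phij}. Hence $|\nabla\Phi(h_r)|\le C_\delta\mathcal E$ on $B'_{r/16}=B'_{4\rho_0}$. Together with \eqref{eq:W}, \eqref{eq:hr} and $E\le1$, this gives
\[
E(4\rho_0)\le C_\delta\big(2^{-\ell}+\rho^{-\ell}E(\rho)^\vartheta\big)^{\vartheta_1}.
\]

If the pair is flat, let $\rho\to0$ and take the largest $\ell$ allowed by \eqref{eq:ell}. We get $E(4\rho_0)\le C_\delta E(1)^{c/\delta}$. In general, take $\rho=\rho_0$ and the largest even $\ell$ that satisfies \eqref{eq:ell} and $(2/\rho_0)^\ell E(\rho_0)^\vartheta\le1$. We get
\[
E(4\rho_0)\le C_\delta\max\{E(\rho_0)^c,E(1)^{c/\delta}\}.
\]
In both cases $c\in(0,1)$ does not depend on $\delta$. Choose $\vartheta_0=c/2$ and $\delta=c/(2L)$. For $\eta$ small, the constant $C_\delta$ is absorbed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:uc}]
Choose $p\ge1$ with $\vartheta_0(1+\rho_0/2)^p\ge2$, and then $L\ge\max\{2^{p+1},(4\rho_0)^{-p}\}$. Take $\eta$ from Proposition \ref{prop:three}, so small that $E(1)\le1/e$. Set
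\[
H=-\log(g+|\nabla d|)\in[1,\infty],\qquad\tau(x)=|x|^{-1}-1 .
\]
Iterating the estimate for flat pairs, we get $E((4\rho_0)^j)\le\exp(-L^j)$ for all $j\ge0$. Hence $H(x)\ge L^{-1}|x|^{-p}$, and
\[
\Lambda:=\inf_{0<|x|<1}H(x)/\tau(x)^p>0 .
\]
Suppose that $\Lambda<\infty$, and take $z$ with $H(z)<2\Lambda\tau(z)^p$. Let $r=|z|(1-|z|)/4$ and $x_0=z-3\rho_0r\,z/|z|$. Then $z\in B'_{4\rho_0r}(x_0)$, and
\[
\tau\ge\tfrac12\tau(z)\ \text{ on }B'_r(x_0),\qquad\tau\ge(1+\rho_0/2)\,\tau(z)\ \text{ on }B'_{\rho_0r}(x_0).
\]
Proposition \ref{prop:three}, applied to the pair rescaled around $x_0$, gives
\[
H(z)\ge\min\{\vartheta_0(1+\rho_0/2)^p,\ 2^{-p}L\}\,\Lambda\tau(z)^p\ge2\Lambda\tau(z)^p .
\]
This is a contradiction. So $\Lambda=\infty$, which proves the theorem.
\end{proof}

\section{Blowups at points of finite order}\label{sec:blow}

In this section and the next, we fix a complementary $\eta$-pair and set $\Sigma=\{x\in B'_{1/2}:d(x)=g(x)=0\}$. Since $d\ge0$, we have $\nabla d=0$ on $\Sigma$. Given $\mu>0$, for $x\in\Sigma$ and $r\le1/2$ we define
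\[
G(x,r)=\|(g,\nabla d)(x+r\,\cdot)\|_{C^\alpha(B_1')},\qquad\Theta(x,r)=r^\mu+\sup_{r\le t\le1/2}(r/t)^\mu G(x,t).
\]
The function $G$ is nondecreasing in $r$, and $G(x,r)\le Cr^{2\alpha}$. Moreover $\Theta(x,Rr)\le R^\mu\Theta(x,r)$ for $R\ge1$. Constants may now depend on $\mu$.

We first freeze the coefficients at $x\in\Sigma$. Let $\xi=\nabla'w_1(x)=-\nabla'w_2(x)$ and $\sigma_x=\sqrt{1+|\xi|^2}$. From $g(x)=0$ we get $1+\partial_yw_i(x)=\sigma_x$. A computation gives
\begin{equation}\label{eq:freeze}
D\ba(\nabla w_i(x))=\sigma_x^{-1}T_iT_i^T,\qquad T_i(z',y)=\big(Q_xz'+(-1)^iy\,\xi/\sigma_x,\ y\big),
\end{equation}
where $Q_x=(\Id-\sigma_x^{-2}\xi\otimes\xi)^{1/2}$. The matrix $Q_x$ is close to $\Id$, and $Q_x,\sigma_x$ are $2\alpha$-H\"older in $x$. We set
\[
d_{x,r}=r^{-1}d(x+rQ_x\,\cdot),\qquad g_{x,r}=(1+\kappa)\,\sigma_x\,g(x+rQ_x\,\cdot).
\]

\begin{lemma}\label{lem:approx}
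For $x\in\Sigma$ and $r\le c$ there is a harmonic function $U_{x,r}$ in $B_1^+$ such that $-\partial_yU_{x,r}=g_{x,r}$ on $B_1'$ and
\[
\|U_{x,r}\|_{C^{1,\alpha}(B_1^+)}\le C\,\Theta(x,r),\qquad\|U_{x,r}-d_{x,r}\|_{C^{1,\alpha}(B_1')}\le Cr^{2\alpha}\Theta(x,r).
\]
\end{lemma}

\begin{proof}
Fix a smooth radial cutoff $\theta$, equal to $1$ on $B'_{1/2}$ and supported in $B_1'$. For $s\le1/2$, consider the pair $w_i^s=w_i(x+s\,\cdot)/s$. Let $W_i^s$ and $\Phi^s$ be its auxiliary functions for $h=\theta\,g(x+s\,\cdot)$. Then $V_i=w_i^s-W_i^s$ has $C^{1,\alpha}$ norm at most $CG(x,s)$.

\smallbreak
\noindent\textbf{Step 1.} (The analytic part) The functions $W_i^s$ and $2W_i^{2s}(\cdot/2)$ both solve $P(\lambda_is^2,0)$ in $B^+_{1/2}$. Their gradients differ by at most $CG(x,2s)$ in $C^\alpha$. By Lemma \ref{lem:taylor},
\[
[W_i^s]_j\le2^{1-j}[W_i^{2s}]_j+C4^jG(x,2s)\qquad(s\le1/4).
\]
For $s>1/4$ we have $[W_i^s]_j\le C4^j$. Iterating, we obtain $[W_i^s]_j\le C4^j\Theta(x,s)$ for all $j\ge\mu+2$.

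Since $d(x)=0$, we also have $|\Phi^s|\le CG(x,s)$ on $B_1'$. So the terms of $\Phi^s$ of degree less than $\mu+2$ form a polynomial bounded by $C\Theta(x,s)$ on $B'_{1/8}$. Hence $\Phi^s$ is holomorphic and bounded by $C\Theta(x,s)$ in a complex ball of universal radius. By Cauchy's estimates,
\[
\widehat\Phi=\sum_{j\ge0}\frac{(-1)^jy^{2j}}{(2j)!}\,\Delta^j(\Phi^s\circ Q_x)
\]
converges in a universal ball $B_{2c_1}$, with $c_1\le1/8$, and is bounded there by $C\Theta(x,s)$. It is harmonic and even in $y$, with trace $\Phi^s\circ Q_x$.

\smallbreak
\noindent\textbf{Step 2.} (The remaining part) In $B^+_{1/2}$, the function $V_i$ solves a linear equation in divergence form, with conormal data $\kappa_ig(x+s\,\cdot)$. Its coefficients $\int_0^1D\ba(\nabla w_i^s-\tau\nabla V_i)\,d\tau$ differ from the matrix \eqref{eq:freeze} by at most $Cs^{2\alpha}$ in $C^\alpha$. Therefore $V=V_1\circ T_1+V_2\circ T_2$ satisfies
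\[
\int(\nabla V-F)\cdot\nabla\varphi=\int g_{x,s}\,\varphi\quad\text{for }\varphi\in C_c^\infty(B_{1/4}),\qquad\|F\|_\alpha\le Cs^{2\alpha}G(x,s).
\]
The trace of $V+\widehat\Phi$ is $d_{x,s}$. Let $\chi\in C_c^\infty(B_{1/4})$ equal $1$ on $B_{1/8}$, and put $U=V+\widehat\Phi-\cT(\chi F)$. Taking $s=r/c_1$, the function $U_{x,r}=U(c_1\,\cdot)/c_1$ has the required properties.
\end{proof}

For $R\ge1$ we put $U^R_{x,r}=R\,U_{x,Rr}(\cdot/R)$. This function is harmonic in $B_R^+$, with Neumann data $g_{x,r}$ and trace close to $d_{x,r}$.

A \emph{global solution} is a harmonic function $v\in C^1(\overline{\R^N_+})$ such that $v\ge0$, $\partial_yv\le0$ and $v\,\partial_yv=0$ on $\R^n$. We write $\|v\|_t=t^{-1}\sup_{B_t^+}|v|$.

\begin{lemma}\label{lem:blow}
Let $x_j\in\Sigma$, $r_j\to0$ and $G_j>0$ be such that $\Theta(x_j,r_j)/G_j$ is bounded. Along a subsequence, $U^R_{x_j,r_j}/G_j\to v$ in $C^1(\overline{B_R^+})$ for every integer $R\ge1$. Here $v$ is a global solution with $v(0)=|\nabla v(0)|=0$ and $v=O(|x|^{\mu+1})$ at infinity. Moreover, for every $t>0$,
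\[
C^{-1}\|v\|_t\le\liminf_j\frac{G(x_j,tr_j)}{G_j}\le\limsup_j\frac{G(x_j,tr_j)}{G_j}\le C\|v\|_t .
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem:approx} and the Ascoli--Arzel\`a theorem, the functions converge along a subsequence for every $R$, to limits that are $O(R^{\mu+1})$. The Cauchy data of each limit are the limits of $d_{x_j,r_j}/G_j$ and $g_{x_j,r_j}/G_j$, which do not depend on $R$. So the limits are restrictions of a single harmonic function $v$. By complementarity, $v$ is a global solution.

The lower bound follows from Theorem \ref{thm:thin}(2). For the upper bound, note that $U^R_{x_j,r_j}/G_j$ solves the thin obstacle problem with the obstacle $(U^R_{x_j,r_j}-d_{x_j,r_j})/G_j$. This obstacle tends to $0$ in $C^{1,\alpha}$. Apply Theorem \ref{thm:thin}(1) in $B_{4t}^+$, and then the doubling inequality of Theorem \ref{thm:thin}(2).
\end{proof}

\begin{lemma}\label{lem:doubling}
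Suppose that $0\in\Sigma$ and that the pair is not flat. Then there are $\mu,r_*,C>0$ such that $\Theta(x,r)\le CG(x,r)$ for all $x\in\Sigma_*:=\Sigma\cap B'_{r_*}$ and $r\le r_*$.
\end{lemma}

\begin{proof}
Choose $\mu$ so large that $\limsup_{r\to0}r^{-\mu}G(0,r)=\infty$, and such that $\mu+1\in(2l,2l+1)$ for an integer $l$. We claim that
\begin{equation}\label{eq:gap}
\Theta(x,r)\le C_*(r^\mu+G(x,r))\qquad\text{for all }x\in\Sigma,\ r\le1/2 .
\end{equation}
Otherwise, there are $x_j,t_j$ with $\Theta(x_j,t_j)>j\,(t_j^\mu+G(x_j,t_j))$. Choose $r_j\in[t_j,1/2]$ with $r_j^{-\mu}G(x_j,r_j)\ge\frac12t_j^{-\mu}\Theta(x_j,t_j)$, and set $G_j=G(x_j,r_j)$. Then $r_j\to0$, and
\[
\Theta(x_j,tr_j)\le2t^\mu G_j\quad\text{for }t\ge t_j/r_j,\qquad G(x_j,t_j)\le2G_j/j .
\]
Lemma \ref{lem:blow} gives a limit $v$, and $v\not\equiv0$ by the upper bound with $t=1$. We must have $t_j/r_j\to0$, since otherwise $v$ would vanish near $0$. Thus $\|v\|_t\le Ct^\mu$ for all $t>0$. By Theorem \ref{thm:thin}(2), $v$ is homogeneous of degree $\mu+1$. This contradicts Theorem \ref{thm:thin}(3), and proves \eqref{eq:gap}.

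Now take $r_*\le1/4$ with $(2r_*)^{-\mu}G(0,r_*)\ge2C_*$. For $x\in\Sigma_*$ we have $G(x,2r_*)\ge G(0,r_*)$. Hence $\Theta(x,r)\ge2C_*r^\mu$ for $r\le r_*$, and the term $C_*r^\mu$ in \eqref{eq:gap} is absorbed.
\end{proof}

\section{Frequency function, measure estimate and rectifiability}\label{sec:measure}

We work under the assumptions of Lemma \ref{lem:doubling}, and constants may depend on the pair. Our goal is the following result.

\begin{proposition}\label{prop:measure}
The set $\Sigma_*$ is $(n-1)$-rectifiable. For $0<t\le r\le1$, every $t$-separated subset of $\Sigma_*$ contained in a ball of radius $r$ has at most $C(r/t)^{n-1}$ points.
\end{proposition}

\subsection{An almost monotone frequency}

For $x\in\Sigma_*$ and small $r$, let $\bar U_{x,r}=U^{100}_{x,r}/G(x,r)$. By Lemmas \ref{lem:approx}--\ref{lem:doubling}, these functions are bounded in $C^{1,\alpha}(B_{100}^+)$. As $r\to0$, every sequence of them has a subsequence that converges in $C^1$ to a nonzero global solution $v$, of polynomial growth, with $v(0)=|\nabla v(0)|=0$. We call such a $v$ a \emph{blowup}.

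Let $U=\bar U_{x,r}$, $z\in\overline{B_2'}$ and $t\in[1/16,16]$. With $S_t(z)=\partial B_t(z)\cap\{y>0\}$, define Almgren's frequency
\[
I_U(z,t)=\frac{t\int_{B_t^+(z)}|\nabla U|^2}{\int_{S_t(z)}U^2}.
\]
A blowup cannot vanish on $S_t(z)$. So, by compactness, the denominator is bounded below for small $r$.

Since $gd=0$ and $g\nabla d=0$, Lemma \ref{lem:approx} gives $(|U|+|\nabla'U|)\,|\partial_yU|\le Cr^{2\alpha}$ on $B'_{100}$. These products are the only terms on $\R^n$ that appear in the Green and Rellich identities on $B_t^+(z)$. Therefore, writing $X$ for the variable in $\R^N_+$,
\begin{equation}\label{eq:almgren}
\partial_tI_U(z,t)=\frac{2\int_{S_t(z)}\big((X-z)\cdot\nabla U-I_U(z,t)\,U\big)^2}{t\int_{S_t(z)}U^2}+O(r^{2\alpha}).
\end{equation}

Next, let $\tilde x\in\Sigma_*\cap B_r(x)$ and $z=Q_x^{-1}(\tilde x-x)/r$. The harmonic functions $t^{-1}U(z+t\,\cdot)$ and $U^{100}_{\tilde x,tr}/G(x,r)$ are bounded in $C^{1,\alpha}(B_4^+)$. Since $|Q_x-Q_{\tilde x}|+|\sigma_x-\sigma_{\tilde x}|\le Cr^{2\alpha}$, their Cauchy data differ by at most $Cr^{2\alpha^2}$. By Theorem \ref{thm:cauchy}, there is $\gamma\in(0,2\alpha)$ such that
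\begin{equation}\label{eq:consistent}
|I_U(z,t)-I_{\bar U_{\tilde x,tr}}(0,1)|\le Cr^\gamma\qquad\text{for }t\in[1/16,16].
\end{equation}

From now on, $r$ is dyadic and at most a small dyadic $r_0$. Define
\[
J(x,r)=I_{\bar U_{x,r}}(0,1)+C_1r^\gamma,\qquad\omega(x,r)=J(x,16r)-J(x,r).
\]
The function $J$ is nonnegative and bounded. It is Borel in $x$, because the construction of $U_{x,r}$ is explicit. For $C_1$ large, \eqref{eq:almgren} and \eqref{eq:consistent} give $J(x,2r)-J(x,r)\ge r^\gamma$. In particular $\omega(x,r)\ge r^\gamma$.

Let $O=B_1(6e_N)$, which lies in $B_{16}(z)\setminus B_1(z)$. By \eqref{eq:almgren} and \eqref{eq:consistent}, $|I_U(z,t)-J(\tilde x,r)|\le C\omega(\tilde x,r)$ for $t\in[1,16]$. Integrating \eqref{eq:almgren} over this interval, we obtain
\begin{equation}\label{eq:hom}
\|(X-z)\cdot\nabla U-J(\tilde x,r)\,U\|^2_{L^2(O)}\le C\omega(\tilde x,r).
\end{equation}

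\begin{lemma}\label{lem:flat}
For $x\in\Sigma_*$ and $r\le r_0$ there is an affine hyperplane $\Pi\subset\R^n$ such that
\[
\dist(\tilde x,\Pi)^2\le Cr^2\omega(\tilde x,r)\qquad\text{for all }\tilde x\in\Sigma_*\cap B_r(x).
\]
\end{lemma}

\begin{proof}
For some $i\le n$, the component $\psi$ of $\partial_iU$ orthogonal to $U$ in $L^2(O)$ has norm at least $c$, provided $r_0$ is small. Otherwise, some blowup $v$ would satisfy $\partial_iv=c_iv$ for all $i\le n$, in $O$ and hence in $\R^N_+$. Polynomial growth forces $c_i=0$. So $v$ would be an affine function of $y$, which is impossible.

The vector $e=\int_O\psi\,\nabla'U$ thus satisfies $|e|\ge c^2$. Pairing the function in \eqref{eq:hom} with $\psi$ gives
\[
\Big|e\cdot z-\int_O\psi\,X\cdot\nabla U\Big|^2\le C\omega(\tilde x,r).
\]
Since $z=Q_x^{-1}(\tilde x-x)/r$, this is the claim.
\end{proof}

\begin{lemma}\label{lem:rigid}
For all $\eps,\rho>0$ there is $\delta>0$ with the following property. Let $x\in\Sigma_*$, $r\le r_0$ and $M\in\R$. Suppose that the set
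\[
\{\tilde x\in\Sigma_*\cap B_r(x):\ M-\delta\le J(\tilde x,r)\le J(\tilde x,16r)\le M\}
\]
is not contained in the $\rho r$-neighborhood of any affine $(n-2)$-plane. Then $J(x,r/16)\ge M-\eps$.
\end{lemma}

\begin{proof}
Take a sequence of counterexamples with $\delta\to0$. Then $r\to0$, because $r^\gamma\le\omega\le\delta$. Along a subsequence, $M$ converges to a limit, still denoted by $M$, and $\bar U_{x,r}$ converges to a blowup $v$. By \eqref{eq:hom} and analyticity, $(X-z)\cdot\nabla v=Mv$ in $\R^N_+$ for $n$ affinely independent points $z\in\R^n$.

So $v$ is invariant along the $(n-1)$-plane $\Pi$ through these points, and homogeneous of degree $M$ around it. In a complex coordinate $\zeta$ normal to $\Pi$, this means $v=\mathrm{Re}(c\,\zeta^M)$. The gradient of $v$ vanishes only on $\Pi$, so $0\in\Pi$. Hence $I_v(0,1/16)=M$. By \eqref{eq:consistent}, $J(x,r/16)\to M$, a contradiction.
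\end{proof}

\subsection{The covering argument}

The numbers $\beta_\nu$ are defined before Theorem \ref{thm:reif}. Let $\nu$ be a measure on $\Sigma_*$ and $x\in\Sigma_*$. For $\tau\le r_0$, let $\tau^*$ be the dyadic number in $[\tau,2\tau)$. Lemma \ref{lem:flat} gives
\begin{equation}\label{eq:beta}
\beta_\nu(x,\tau)^2\le C\tau^{1-n}\int_{B_\tau(x)}\omega(\tilde x,\tau^*)\,d\nu(\tilde x).
\end{equation}

\begin{lemma}\label{lem:pack}
There are $\eps_0,C_0>0$ with the following property. Let $r\le r_0/64$. Let $B_{r_i}(x_i)$ be finitely many disjoint balls, with dyadic radii $r_i\le r$, whose centers lie in $\Sigma_*$ and in a ball of radius $r$. If $J(x_i,64r)-J(x_i,r_i)\le\eps_0$ for all $i$, then $\sum_ir_i^{n-1}\le C_0r^{n-1}$.
\end{lemma}

\begin{proof}
We may assume that there are at least two balls. Let $\nu=\sum r_i^{n-1}\delta_{x_i}$. Let $\Lambda$ be the supremum of $s^{1-n}\nu(B_s(z))$ over the balls $B_s(z)$ that contain at least two centers. It is finite, and it suffices to consider $s\le r$.

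We have $\beta_\nu(x_i,\tau)=0$ unless $B_\tau(x_i)$ contains another center. In that case, each center $x_j\in B_\tau(x_i)$ satisfies $r_j\le\tau$ and $\nu(B_\tau(x_j))\le\Lambda\tau^{n-1}$. So, for $s\le4r$, \eqref{eq:beta} and Fubini's theorem give
\[
\int_{B_s(z)}\int_0^s\beta_\nu^2\,\frac{d\tau}\tau\,d\nu\le C\Lambda\sum_{x_j\in B_{2s}(z),\,r_j\le s}r_j^{n-1}\int_{r_j}^s\omega(x_j,\tau^*)\frac{d\tau}\tau\le C\eps_0\Lambda\,\nu(B_{2s}(z)).
\]
The left side vanishes unless $B_{2s}(z)$ contains two centers. It is therefore at most $C\eps_0\Lambda^2s^{n-1}$.

Now let $s\le r$, and let $B_s(z)$ contain two centers. The balls centered in $B_s(z)$ lie in $B_{3s}(z)$. Theorem \ref{thm:reif}(1), applied to them in $B_{4s}(z)$, gives $s^{1-n}\nu(B_s(z))\le C\max\{1,\eps_0^{1/2}\Lambda\}$. For $\eps_0$ small, it follows that $\Lambda\le C$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:measure}]
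It suffices to consider dyadic $t\le r\le r_0/64$. Fix $t$. For $M\in\R$, let $\Lambda(M)$ be the supremum of $(t/r)^{n-1}\#D$ over the dyadic $r\in[t,r_0/64]$ and the $t$-separated sets $D\subset\Sigma_*$ that lie in a ball of radius $r$ and satisfy $J(\cdot,64r)\le M$ on $D$. Then $\Lambda(M)<\infty$, and $\Lambda(M)=0$ for $M<0$. Let $\rho\le1/64$ be dyadic, and take $\delta$ from Lemma \ref{lem:rigid} with $\eps=\eps_0$.

Consider such a set $D$. For $x\in D$ and dyadic $s\le r$, call $(x,s)$ \emph{thin} if
\[
F(x,s)=\{\tilde x\in D\cap B_s(x):J(\tilde x,s)\ge M-\delta\}
\]
lies in the $\rho s$-neighborhood of an affine $(n-2)$-plane. Let $s_x$ be the largest $s\in[t,r]$ such that $(x,s)$ is thin, and let $s_x=t$ if there is none. If $s_x<r$, then $(x,2s_x)$ is not thin. In that case $J(x,s_x/8)\ge M-\eps_0$, by Lemma \ref{lem:rigid}.

By Vitali's lemma, there are $x_i\in D$ such that, with $s_i=s_{x_i}$, the balls $B_{s_i/8}(x_i)$ are disjoint and the balls $B_{s_i}(x_i)$ cover $D$. At most $C$ of them have $s_i=r$, and Lemma \ref{lem:pack} applies to the others. So $\sum s_i^{n-1}\le Cr^{n-1}$, with $C$ independent of $\rho$.

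If $\rho s_i<t$, then $B_{s_i}(x_i)$ contains at most $C\rho^{-n}$ points of $D$. Otherwise $(x_i,s_i)$ is thin, and $F(x_i,s_i)$ is covered by $C\rho^{2-n}$ balls of radius $\rho s_i$. The other points of $D\cap B_{s_i}(x_i)$ satisfy $J(\cdot,s_i)<M-\delta$, and they are covered by $C$ balls of radius $s_i/64$. Summing over $i$, we get
\[
\Lambda(M)\le C_2\big(\rho\Lambda(M)+\Lambda(M-\delta)+\rho^{-n}\big),
\]
with $C_2$ independent of $\rho$ and $t$. Choose $\rho\le1/(2C_2)$. Then $\Lambda(M)\le C(1+\Lambda(M-\delta))$. Since $J$ is bounded, finitely many iterations give the required bound, uniformly in $t$.

In particular, $\nu=\cH^{n-1}|_{\Sigma_*}$ satisfies $\nu(B_r(x))\le Cr^{n-1}$. By \eqref{eq:beta} and Fubini's theorem,
\[
\int\int_0^{r_0}\beta_\nu^2\,\frac{d\tau}\tau\,d\nu\le C\,\nu(\Sigma_*)\sup J<\infty .
\]
Theorem \ref{thm:reif}(2) shows that $\Sigma_*$ is rectifiable.
\end{proof}

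\section{Conclusion of the proof}\label{sec:end}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Consider the complementary pair of Section \ref{sec:half}, for which $0\in\Sigma$. If it is flat, Theorem \ref{thm:uc} and $d(0)=0$ give $d=g=0$ near $0$. This is alternative (1). If it is not flat, alternative (2) follows from Proposition \ref{prop:measure}, since $\mathcal D$ is a $C^1$ graph over $\Sigma$ near $0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We use the notation and the conclusions of Theorem \ref{thm:MST}. The sets $\Gamma_{TP}(\partial\Omega_i)=\partial\Omega_i\cap\bigcup_{j\ne i}\partial\Omega_j$ and $\Gamma_B(\partial\Omega_i)$ are compact, and so are $\cB$ and $\cB_\partial$.

Let $x_0\in\cB\cap\partial\Omega_i\cap\partial\Omega_j$, with $i\ne j$. By continuity, the gradients of the two eigenfunctions have modulus $m$ at $x_0$, and at all nearby points of $\cB$. Apply Theorem \ref{thm:local} to $u_i/m$ and $u_j/m$, with $\kappa=1$. Alternative (1) is excluded, because $x_0$ is a limit of one-phase points. Since $\cB\subset\mathcal D$ near $x_0$, item (1) follows by compactness.

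Near a regular one-phase point, $\partial\Omega_i$ is analytic by \cite{KN}. Near a two-phase point outside $\cB$, the two boundaries coincide. Divide the eigenfunctions by the common modulus of their gradients at that point, and apply the hodograph transform. The functions $w_1,w_2$ satisfy the analytic boundary conditions $w_1+w_2=0$ and $\ba_N(\nabla w_1)=\ba_N(\nabla w_2)$. The linearization at the origin is a Dirichlet problem for $w_1+w_2$ and a Neumann problem for $w_1-w_2$. So the boundary is analytic by Theorem \ref{thm:morrey}, as in \cite{KNS}. This proves (2).

Finally, suppose that $\partial\Omega$ is analytic, and let $x_0\in\cB_\partial\cap\partial\Omega_i$. The Cauchy--Kovalevskaya theorem gives a harmonic function near $x_0$ that is positive outside $\overline\Omega$, vanishes on $\partial\Omega$, and has gradient of modulus $1$ there. Apply Theorem \ref{thm:local} to $u_i/m$ and this function, with $D_1=\Omega_i$, $D_2=\R^N\setminus\overline\Omega$ and $\kappa=0$. As before, we obtain (1) for $\cB_\partial$. Near a point of $\Gamma_B(\partial\Omega_i)\setminus\cB_\partial$, the boundary $\partial\Omega_i$ coincides with $\partial\Omega$. This proves (3).
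\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:bern}]
By \cite{DSV1}, near a two-phase point both free boundaries are $C^{1,2\alpha}$ for some $\alpha>0$. Moreover, $|\nabla u_\pm|^2=\Lambda_\pm$ at one-phase points, and $|\nabla u_+|^2-\Lambda_+=|\nabla u_-|^2-\Lambda_-\ge0$ at two-phase points. The branching set is the same for the two phases, so we may assume $\Lambda_+\le\Lambda_-$. At each branching point, apply Theorem \ref{thm:local} to $u_\pm/\sqrt{\Lambda_\pm}$, with $\kappa=\Lambda_+/\Lambda_-$.
\end{proof}

\appendix
\section{Results quoted from the literature}

\begin{theorem}[{\cite[Theorems 1.1 and 5.1, Propositions 4.3 and 5.14]{MST}}]\label{thm:MST}
Let $(\Omega_1,\dots,\Omega_k)$ solve \eqref{eq:pb}, and let $u_i$ be the positive $L^2$-normalized first eigenfunction of $\Omega_i$. There is $m>0$ such that $|\nabla u_i|=m$ at the regular one-phase points of every $\partial\Omega_i$.

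A point of $\partial\Omega_i\cap\partial\Omega_j$, $i\ne j$, lies in $\Omega$ and on no third boundary. Near it, $\Omega_i$ and $\Omega_j$ are of class $C^{1,2\alpha}$ for some $\alpha>0$. On $\partial\Omega_i\cap\partial\Omega_j$ we have $|\nabla u_i|=|\nabla u_j|\ge m$.

If $\Omega$ is $C^{1,1}$, then $\Omega_i$ is $C^{1,1/2}$ near $\Gamma_B(\partial\Omega_i)$, and $|\nabla u_i|\ge m$ on this set.
\end{theorem}

For the last inequality, see \cite{RTV}. It also follows from Hadamard's formula: move $\partial\Omega_i$ inwards near a point of $\partial\Omega$, and restore the volume near a regular one-phase point.

\begin{theorem}[\cite{Mor}]\label{thm:morrey}
Consider an analytic elliptic system in divergence form in $B_1^+$, with analytic boundary conditions on $B_1'$ of conormal or Dirichlet type that satisfy the complementing condition. Every $C^{1,\alpha}$ weak solution is analytic up to $B_1'$.
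\end{theorem}

Here the initial smoothness required in \cite{Mor} comes from tangential difference quotients and the Schauder estimates. A complex-valued equation is regarded as a real system.

\begin{theorem}\label{thm:thin}
The following facts hold for the thin obstacle problem.
\begin{enumerate}
\item \cite[Theorem 1]{RS} Let $\alpha<1/2$. Let $U\in C^1(\overline{B_1^+})$ be harmonic, with $U\ge\psi$, $\partial_yU\le0$ and $(U-\psi)\partial_yU=0$ on $B_1'$. Then
\[
\|U\|_{C^{1,\alpha}(B^+_{1/2})}\le C\big(\|U\|_{L^\infty(B_1^+)}+\|\psi\|_{C^{1,\alpha}(B_1')}\big).
\]
\item \cite{ACS} Let $v\not\equiv0$ be a global solution with $v(0)=0$ and $v=O(|x|^{\mu+1})$ at infinity. Then $I_v(0,t)$ is nondecreasing and at most $\mu+1$, and it is constant only if $v$ is homogeneous. Consequently, with $C=C(N,\mu)$,
\[
\|v\|_{2t}\le C\|v\|_t,\qquad\|v\|_t\le C\sup_{B_t'}|\nabla v| .
\]
If $t^{-\mu}\|v\|_t$ is bounded on $(0,\infty)$, then $v$ is homogeneous of degree $\mu+1$.
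\item \cite[Theorem 1]{FrS} No nonzero homogeneous global solution has degree in $(2l,2l+1)$, $l\in\mathbb N$.
\end{enumerate}
\end{theorem}

The second inequality in (2) follows from the first by compactness, using (1) and uniqueness for the Cauchy problem.

\begin{theorem}[{\cite[Theorem 1.7]{ARRV}, with interpolation}]\label{thm:cauchy}
There are $C,\gamma_0>0$ with the following property. If $U$ is harmonic in $B_4^+$, $\|U\|_{C^{1,\alpha}(B_4^+)}\le1$, and $|U|+|\nabla U|\le\eps$ on $B_4'$, then $\|U\|_{C^1(B_1^+)}\le C\eps^{\gamma_0}$.
\end{theorem}

For a measure $\nu$ on $\R^n$, set $\beta_\nu(x,\tau)^2=\inf_\Pi\tau^{-n-1}\int_{B_\tau(x)}\dist(\cdot,\Pi)^2\,d\nu$, where $\Pi$ ranges over the affine hyperplanes.

\begin{theorem}\label{thm:reif}
The following facts hold in $\R^n$.
\begin{enumerate}
\item \cite[Theorem 1.1]{Mis}, refining \cite{NV}. Let $B_{r_i}(x_i)\subset B_2$ be disjoint balls, and let $\nu=\sum r_i^{n-1}\delta_{x_i}$. Suppose that
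\[
\int_{B_s(z)}\int_0^s\beta_\nu^2\,\frac{d\tau}\tau\,d\nu\le Ks^{n-1}\qquad\text{for every ball }B_s(z)\subset B_2 .
\]
Then $\nu(B_1)\le C(n)\max\{1,K^{1/2}\}$.
\item \cite{AT} Let $S$ be a Borel set with $\cH^{n-1}(S)<\infty$, and let $\nu=\cH^{n-1}|_S$. If $\int_0^1\beta_\nu(x,\tau)^2\frac{d\tau}\tau<\infty$ for $\nu$-a.e.\ $x$, then $S$ is $(n-1)$-rectifiable.
\end{enumerate}
\end{theorem}

\end{document}
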